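\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}{Assumption}
\renewcommand{\theass}{\Roman{ass}}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\wh}{\widehat}
\newcommand{\dtv}{\mathrm{d}_{\mathrm{TV}}}
\newcommand{\dk}{\mathrm{d}_{\mathrm{K}}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\Exp}{Exp}

\begin{document}
\title[Berry--Esseen bounds for random optimization problems]{Berry--Esseen bounds for minimal spanning trees and all matroid optimization problems}
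\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fluctuations of the minimal weight of a basis in an arbitrary matroid, for a class of i.i.d.\ weights containing the uniform and exponential laws. We determine the variance up to a constant factor and prove a Berry--Esseen bound in total variation. For exponential weights this gives a necessary and sufficient condition for the Central Limit Theorem. For every transitive matroid of rank $r$ the rate is $r^{-1/2}$. In particular, we obtain the rate $n^{-1/2}$ for the Minimal Spanning Tree Problem on the complete graph and on lattice boxes with $n$ vertices. For spanning trees with exponential weights, the bounds extend to the log-partition function, uniformly in the temperature. Finally, for the Euclidean minimal spanning tree on $n$ random points in any dimension $d\ge2$, we prove the rate $n^{-1/2}$ up to a logarithmic factor.
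\end{abstract}
\subjclass[2020]{Primary: 60F05, 90C27, 05B35, 60D05, 82B44}
\keywords{Minimal Spanning Tree, Matroid, Central limit theorem, Berry--Esseen bound, Partition function, Stein kernel}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In a random optimization problem, one puts random weights on the edges of a graph and looks for the lightest subgraph of a prescribed type. The optimal value is a sum of many small weights, so it is natural to expect Gaussian fluctuations. However, whether a given edge is used may depend on weights arbitrarily far away. For this reason central limit theorems (CLT) have mostly been proved one model at a time, and the known rates of convergence are often far from those for independent sums.

Dey and Terlov~\cite{DT} proved limit theorems for an abstract class of mean-field problems by replacing the optimum with a Gibbs measure at a fixed inverse temperature $\beta$. They ask what happens when $\beta$ grows with the size of the graph, up to true optimization. They also point out that no rate is known in Janson's CLT~\cite{Janson} for the minimal spanning tree problem (MSTP) on the complete graph.

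In this work, we develop a general theory of true optimization for the problems solved by the greedy algorithm, that is, for matroids. It needs no symmetry, no geometry, and no information about the associated percolation process. Our main contributions are as follows.

\begin{enumerate}
\item For \emph{every} matroid, we find the order of the variance of the optimum and bound its total variation distance to the normal law (Theorem~\ref{thm:matroid}). Both depend only on the probabilities with which the elements are used.
\item For exponential weights, we characterize the sequences of matroids that obey the CLT (Theorem~\ref{thm:iff}).
\item For spanning trees, we prove a CLT for the log-partition function with a rate that is uniform in $\beta\in(0,\infty]$ (Theorem~\ref{thm:gibbs}). On the complete graph it covers the whole range from fixed temperature to the ground state.
\item For the Euclidean MSTP in any dimension $d\ge2$, we prove the rate $n^{-1/2}(\log n)^C$, for both Poisson and i.i.d.\ points (Theorem~\ref{thm:euclid}). For $d\ge3$, the best earlier rate known to us is a power of $1/\log n$.
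\end{enumerate}

\subsection{Road map}
Section~\ref{sec:review} reviews earlier work, and Section~\ref{sec:highlight} specializes our results to the complete graph. Sections~\ref{sec:setup}--\ref{sec:tools} contain the assumptions, the notation, the idea of the proof, and two standard tools. The main results are stated in Section~\ref{sec:main}, extended to random points in Section~\ref{sec:ext}, and applied in Section~\ref{sec:appl}. Section~\ref{sec:proofs} contains the proofs, and Section~\ref{sec:future} discusses what remains open.

\subsection{Review of random optimization problems}\label{sec:review}

\subsubsection{Minimal Spanning Tree Problem (MSTP)}
Frieze~\cite{Frieze} showed that on $K_n$ with uniform weights the optimum converges to $\zeta(3)$. Janson~\cite{Janson} proved a CLT, with asymptotic variance $(6\zeta(4)-4\zeta(3))/n$; see~\cite{JW} for this constant. Laws of large numbers are also known on other graphs, including the hypercube~\cite{Penrose} and regular graphs with good expansion~\cite{BFM}. The Gibbs measure on spanning trees with growing $\beta$ was studied in~\cite{MSS}, with emphasis on its geometry.

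For random points in $\R^d$, CLTs were proved by Kesten and Lee~\cite{KL} and, for Poisson points in the plane, by Alexander~\cite{Alexander}. Kesten and Lee asked for a rate of convergence. Chatterjee and Sen~\cite{CS} obtained the first rates, by combining Stein's method with a quantitative Burton--Keane argument. Their bounds are small powers of $1/n$ on lattices and for Poisson points in the plane, and a power of $1/\log n$ for Poisson points in dimension $d\ge3$. Multivariate versions appear in~\cite{LPY}. These are the results closest to ours. On lattices, \cite{CS} allows more general weight distributions than we do.

\subsubsection{Other matroid problems}
Spanning trees are the bases of the graphic matroid. Other random matroid problems include the lightest union of $k$ edge-disjoint spanning trees~\cite{FJ} and the minimal spanning acycle of a weighted simplicial complex~\cite{HS,HK}. We know of no earlier CLT for general matroids.

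\subsubsection{Matchings and tours}
Mordant~\cite{Mordant} recently proved the CLT for the random assignment problem. For matchings on sparse graphs see~\cite{Cao,JLS}, and for planar tours and matchings see~\cite{Su}. These problems are not matroid problems, and our results do not cover them; see Section~\ref{sec:future}.

\subsection{Highlight of the main results in application to MSTP on $K_n$}\label{sec:highlight}
For a random variable $W$ we write $\wh W=(W-\E W)/\sqrt{\var W}$, and $Z$ denotes a standard normal variable.

\begin{thm}\label{thm:Kn}
Let $W_n$ be the weight of the minimal spanning tree of $K_n$, $n\ge2$, with i.i.d.\ $\mathrm{Uniform}(0,1)$ or $\Exp(1)$ weights. Then $\dtv(\wh W_n,Z)\le C/\sqrt n$.
\end{thm}

\begin{thm}\label{thm:Knbeta}
Give the edges of $K_n$, $n\ge2$, i.i.d.\ $\Exp(1)$ weights $\omega_e$. Let $L_{n,\beta}=\log\sum_B\exp(-\beta\sum_{e\in B}\omega_e)$, where $B$ runs over the spanning trees. Then, uniformly in $n$ and $\beta\in(0,\infty)$,
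\[
\var L_{n,\beta}\asymp\frac{\beta^2}{1+\min(\beta,n)}
\qquad\text{and}\qquad
\dtv(\wh L_{n,\beta},Z)\le C\,\frac{\sqrt{1+\min(\beta,n)}}{n}.
\]
\end{thm}

Thus the bound is of order $1/n$ in the fixed temperature regime of~\cite{DT}, and it grows to order $1/\sqrt n$ as $\beta$ reaches $n$.

\subsection{Setup and Assumptions}\label{sec:setup}
Let $E$ be a set with $N$ elements, and let $\cS$ be a nonempty family of $r$-element subsets of $E$, where $r\ge1$. For $x\in\R^E$ write $x(B)=\sum_{e\in B}x_e$. For $\beta\in(0,\infty)$, the free energy and the Gibbs marginals are
\[
F_\beta(x)=-\frac1\beta\log\sum_{B\in\cS}e^{-\beta x(B)},
\qquad
p_e(x)=\frac{\sum_{B\in\cS,\,B\ni e}e^{-\beta x(B)}}{\sum_{B\in\cS}e^{-\beta x(B)}}.
\]
For $\beta=\infty$, let $F_\infty(x)=\min_{B\in\cS}x(B)$, and let $p_e(x)$ be the indicator that $e$ belongs to the minimizer.

\begin{ass}\label{as:problem}
Either $\beta=\infty$ and $\cS$ is the set of bases of a matroid, or $\beta<\infty$ and $\cS$ is the set of spanning trees of a connected graph.
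\end{ass}

In the first case, we break ties between equal weights by a fixed order on $E$. Then $p_e(x)=1$ if and only if $e$ is not spanned by the elements that precede it. In the second case, give each edge $f$ the conductance $e^{-\beta x_f}$. Kirchhoff's formula says that
\begin{equation}\label{eq:kirchhoff}
p_e(x)=\frac{e^{-\beta x_e}R}{1+e^{-\beta x_e}R},
\end{equation}
where $R\in[0,\infty]$ is the effective resistance between the ends of $e$ in the graph without $e$; see~\cite{LyP}. By these descriptions and Rayleigh monotonicity, in both cases
\begin{itemize}
\item[(P1)] $\sum_ep_e(x)=r$, and $p(x)$ is unchanged when the same constant is added to all coordinates;
\item[(P2)] $p_e(x)$ is nondecreasing in $x_f$ for every $f\ne e$.
\end{itemize}
It follows that $p_e(x)$ is nonincreasing in $x_e$.

\begin{ass}\label{as:weights}
The weights are $\omega_e=h(\xi_e)$, where the $\xi_e$ are i.i.d.\ $\Exp(1)$. The function $h$ is Lipschitz with $0\le h'\le1$, and $h'\ge c_0>0$ on $[0,1]$. If $\beta<\infty$, then $h(y)=y$.
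\end{ass}

The choice $h(y)=1-e^{-y}$ gives uniform weights. After rescaling, every law with a density bounded above and below on its supporting interval is allowed when $\beta=\infty$.

Our object of study is $W=F_\beta(\omega)$. When $\beta=\infty$, the greedy basis for $\xi$ is also optimal for $\omega$. Hence, in both cases, $W$ is a Lipschitz function of $\xi$, with partial derivatives
\[
q_e(\xi):=h'(\xi_e)\,p_e(\xi).
\]

\subsection{Notations}\label{sec:notation}
\begin{itemize}
\item $\sigma^2=\var W$.
\item $\xi^{f,t}$ is the vector $\xi$ with the coordinate $\xi_f$ replaced by $t$.
\item $\theta_e=\E p_e(\xi)$ is the probability that $e$ is used, and $\theta=\max_e\theta_e$.
\item $P_e(y)=\E p_e(\xi^{e,y})$, and $\alpha=\max_eP_e(0)\le1$.
\item $m=\sum_e\E[\xi_e^2p_e(\xi)]$ and $S=\sum_e\theta_e^3$.
\item $\cF_t$ is the $\sigma$-field that reveals the set $\{e:\xi_e\le t\}$ and the values of $\xi$ on it.
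\item $\dtv$ and $\dk$ are the total variation and Kolmogorov distances.
\item $C$ and $c$ are positive constants that depend only on $c_0$, or only on $d$ in the Euclidean problem. The relation $\asymp$ means equality up to such constants.
\end{itemize}

\subsection{Heuristic}\label{sec:heuristic}
Quantitative CLTs usually control the change in the \emph{value} when one weight is resampled. For the MSTP this change depends on connections near the critical point of percolation, and it is hard to localize.

We use the \emph{gradient} instead. At $\beta=\infty$ it records the optimal basis, and resampling one weight exchanges at most one element of that basis. We do not know where the exchange happens, but we never need to.

To get the right scale, we reveal the weights in increasing order, as in Kruskal's algorithm. The conditional probability that an unrevealed element is used never exceeds its initial value $\theta_e$. So the martingale $\E[W\mid\cF_t]$ has jumps of size at most $\theta$, and each revealed element moves a total probability of at most one to itself from the others. This suggests that $W$ behaves like a sum of independent terms of size at most $\theta$, with Berry--Esseen bound $\theta/\sigma$.

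\subsection{Stein kernels}\label{sec:tools}
We use two standard facts. The first goes back to~\cite{CPU}; see also~\cite{Chatterjee09}.

\begin{lem}\label{lem:stein}
Let $W,T\in L^2$, with $\sigma^2=\var W>0$. Suppose that $\E[(W-\E W)\phi(W)]=\E[T\phi'(W)]$ for all $C^1$ functions $\phi$ with bounded derivative. Then $\dtv(\wh W,Z)\le2\sqrt{\var T}/\sigma^2$.
\end{lem}

The second is the Clark--Ocone formula for Poisson processes~\cite{LaP}. We apply it to independent unit-rate processes whose first points are the $\xi_e$.

\begin{lem}\label{lem:CO}
Let $\Phi(\xi)\in L^2$. On $\{\xi_f>t\}$, put $J_f(t)=\E[\Phi(\xi^{f,t})-\Phi(\xi)\mid\cF_t]$, regarded as a function of $t$ and $(\xi_e)_{e\ne f}$. Then
\[
\Phi-\E\Phi=\sum_f\Big(J_f(\xi_f)-\int_0^{\xi_f}J_f(t)\,dt\Big),
\qquad
\var\Phi=\sum_f\E\int_0^{\xi_f}J_f(t)^2\,dt.
\]
\end{lem}

\section{Main results}\label{sec:main}

The results of this section rest on one inequality.

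\begin{thm}[General bound]\label{thm:master}
Under Assumptions~\ref{as:problem} and~\ref{as:weights},
\[
\dtv(\wh W,Z)\le\frac{6\,\theta\sqrt{\alpha m}}{\sigma^2}.
\]
\end{thm}

\begin{thm}[Berry--Esseen bound for every matroid]\label{thm:matroid}
Let $W$ be the minimal weight of a basis of a matroid, with weights as in Assumption~\ref{as:weights}. Then
\[
c\sum_e\theta_e^3\le\var W\le\sum_e\theta_e^3
\qquad\text{and}\qquad
\dtv(\wh W,Z)\le C\,\frac{\max_e\theta_e}{\big(\sum_e\theta_e^3\big)^{1/2}}.
\]
For $\Exp(1)$ weights one can take $c=1/3$ and $C=26$.
\end{thm}

\begin{rem}
The bound cannot be improved in general. If $E$ is the only basis, it is of order $r^{-1/2}$. For exponential weights $W$ then has the $\mathrm{Gamma}(r)$ law, and the distance to the normal law has exactly this order.
\end{rem}

\begin{thm}[Criterion for the CLT]\label{thm:iff}
For any sequence of matroids with $\Exp(1)$ weights, $\wh W\Rightarrow Z$ if and only if
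\[
\frac{\max_e\theta_e^2}{\sum_e\theta_e^3}\longrightarrow0.
\]
In that case the convergence holds in total variation.
\end{thm}

\begin{thm}[CLT for the log-partition function]\label{thm:gibbs}
Let $\cS$ be the set of spanning trees of a connected graph with $n\ge2$ vertices and $N$ edges, with $\Exp(1)$ weights. The following hold for all $\beta\in(0,\infty]$.
\begin{enumerate}
\item[(a)] $\dtv(\wh W,Z)\le26\,N^2/(n-1)^{5/2}$.
\item[(b)] If the graph is edge-transitive, then
\[
\var W\asymp\frac{n^2}{N^2}\Big(n+\frac{N}{1+\beta}\Big)
\qquad\text{and}\qquad
\dtv(\wh W,Z)\le C\Big(n+\frac N{1+\beta}\Big)^{-1/2}.
\]
\end{enumerate}
\end{thm}

\section{Extensions of main results}\label{sec:ext}

\subsection{Application to random points}
In the Euclidean problem the edge weights are dependent, and the optimum is not monotone in the set of points. What survives is that inserting a point changes only a bounded number of edges of the tree. This turns out to be enough.

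\begin{thm}[Euclidean MSTP]\label{thm:euclid}
Let $d\ge2$ and $\Lambda=[0,n^{1/d}]^d$. Let $L_n$ be the length of the minimal spanning tree on $n$ i.i.d.\ uniform points in $\Lambda$, or on a Poisson process of unit intensity in $\Lambda$. Then, for all large $n$,
\[
\dk(\wh L_n,Z)\le\frac{(\log n)^C}{\sqrt n}.
\]
\end{thm}

\section{Applications}\label{sec:appl}

Since $\sum_e\theta_e=r$, we always have
\begin{equation}\label{eq:powermean}
S\ge r^3/N^2.
\end{equation}

\subsection{Transitive matroids}
If the automorphisms of a matroid act transitively on $E$, then $\theta_e=r/N$ for all $e$. Theorem~\ref{thm:matroid} gives the following.

\begin{cor}\label{cor:transitive}
For a transitive matroid, $\var W\asymp r^3/N^2$ and $\dtv(\wh W,Z)\le C/\sqrt r$.
\end{cor}

This proves Theorem~\ref{thm:Kn}. Theorem~\ref{thm:Knbeta} is Theorem~\ref{thm:gibbs}(b) for $K_n$, since $L_{n,\beta}=-\beta W$. For fixed $k$, Corollary~\ref{cor:transitive} also gives a CLT with rate
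\begin{itemize}
\item $O(2^{-n/2})$ for the MSTP on the hypercube $\{0,1\}^n$;
\item $O(n^{-1/2})$ for the lightest union of $k$ edge-disjoint spanning trees of $K_n$;
\item $O(n^{-1/2})$ for the lightest spanning subgraph of $K_n$ that is generically rigid in $\R^k$;
\item $O(n^{-k/2})$ for the minimal spanning $k$-acycle of the complete complex on $n$ vertices.
\end{itemize}

\subsection{Minimal spanning tree problem on general graphs}

\begin{cor}\label{cor:graphs}
For the MSTP on a connected graph with $n\ge2$ vertices, average degree $D$ and edge-connectivity $\lambda$,
\[
\dtv(\wh W,Z)\le\frac{CD}{\sqrt n}\,\min\Big(1,\frac{\log n}\lambda\Big).
\]
\end{cor}

\begin{proof}
By~\eqref{eq:powermean}, $\sqrt S\ge c\sqrt n/D$. When Kruskal's algorithm has $k+1$ components, at least $\lambda(k+1)/2$ edges join different components. Hence inequality~\eqref{eq:thetaN} below gives $\theta\le2\log n/\lambda$. Also $\theta\le1$. Now apply Theorem~\ref{thm:matroid}.
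\end{proof}

In particular, the rate is $O(n^{-1/2})$ for boxes of $\mathbb Z^d$ with $n$ vertices, for each fixed $d$. For exponential weights, Theorem~\ref{thm:gibbs}(a) gives the same rate at all temperatures. Some condition on the graph is needed: for two large cliques joined by a single edge, the weight of that edge dominates the fluctuations.

\section{Proofs of main results}\label{sec:proofs}

We repeatedly use that, for an $\Exp(1)$ variable $\xi'$ and an absolutely continuous function $\psi$ whose derivative has polynomial growth,
\begin{equation}\label{eq:ibp}
\E\psi(t+\xi')-\psi(t)=\E\psi'(t+\xi').
\end{equation}

\subsection{Proof of the general bound}

Let $\xi'$ be an independent copy of $\xi$. Define $x^t_f=\xi_f$ if $\xi_f\le t$, and $x_f^t=t+\xi_f'$ otherwise. Given $\cF_t$, the vector $x^t$ has the same law as $\xi$. We compute all conditional expectations by averaging over $\xi'$ in this way. Set
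\begin{gather*}
g_e(t)=\1_{\xi_e>t}\,\E[p_e(\xi)\mid\cF_t],\qquad
k_e(t)=\1_{\xi_e>t}\,\E[q_e(\xi)\mid\cF_t],\\
\pi_e(t)=\1_{\xi_e>t}\,\E[p_e(\xi^{e,t})\mid\cF_t].
\end{gather*}
We have $x_f^t-t\le\xi_f'$ for all $f$, with equality whenever $\xi_f>t$. Hence (P1) and (P2) give
\begin{equation}\label{eq:mono}
0\le k_e(t)\le g_e(t)\le\theta_e,\qquad 0\le\pi_e(t)\le P_e(0)\le\alpha.
\end{equation}

\begin{lem}\label{lem:kernel}
The variable $T=\sum_eq_e(\xi)\int_0^\infty k_e(t)\,dt$ satisfies the identity in Lemma~\ref{lem:stein}. Moreover,
\begin{equation}\label{eq:variance}
\sigma^2=\sum_e\E\int_0^\infty k_e(t)^2\,dt.
\end{equation}
\end{lem}

\begin{proof}
On $\{\xi_e>t\}$, $k_e(t)$ is a function $\kappa_e(t)$ of $t$ and the other coordinates of $\xi$. By~\eqref{eq:ibp}, the integrand of Lemma~\ref{lem:CO} for $\Phi=W$ is $J_e=-\kappa_e$. This gives~\eqref{eq:variance} and
\[
W-\E W=\sum_e\big(K_e(\xi_e)-\kappa_e(\xi_e)\big),\qquad\text{where } K_e(y)=\int_0^y\kappa_e(t)\,dt.
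\]
Fix the coordinates other than $\xi_e$. Apply~\eqref{eq:ibp} with $t=0$ to $\psi(y)=\phi(W(\xi^{e,y}))K_e(y)$, which vanishes at zero. We get
\[
\E\big[\phi(W)\big(K_e(\xi_e)-\kappa_e(\xi_e)\big)\big]=\E\big[\phi'(W)\,q_e(\xi)K_e(\xi_e)\big].
\]
Summing over $e$ completes the proof.
\end{proof}

For $t<\xi_f$, define the probability displaced by lowering $\xi_f$ to $t$:
\[
\delta_e^{f,t}=p_e(\xi)-p_e(\xi^{f,t})\quad(e\ne f),\qquad\delta_f^{f,t}=p_f(\xi).
\]
By (P1) and (P2),
\begin{equation}\label{eq:delta}
\delta_e^{f,t}\ge0\qquad\text{and}\qquad\sum_e\delta_e^{f,t}=p_f(\xi^{f,t}).
\end{equation}

\begin{lem}\label{lem:transport}
We have $\displaystyle\sum_f\E\int_0^{\xi_f}\sum_e(\xi_e-t)_+^2\,\delta_e^{f,t}\,dt\le m$.
\end{lem}

\begin{proof}
Convolving $p$ with a smooth compactly supported probability density preserves (P1) and (P2). By dominated convergence, we may therefore assume that $p$ is smooth with bounded derivatives.

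Fix $e$. For $f\ne e$, identity~\eqref{eq:ibp} in the variable $\xi_f$ gives
\[
\E\big[\1_{\xi_f>t}(\xi_e-t)_+^2\,\delta_e^{f,t}\big]
=\E\big[\1_{\xi_f>t}(\xi_e-t)_+^2\,\partial_fp_e\big]
\le\E\big[(\xi_e-t)_+^2\,\partial_fp_e\big].
\]
By (P1), $\sum_{f\ne e}\partial_fp_e=-\partial_ep_e$. After integration over $t$, the terms with $f\ne e$ thus contribute at most
\[
-\tfrac13\E[\xi_e^3\,\partial_ep_e]=\E[\xi_e^2p_e]-\tfrac13\E[\xi_e^3p_e],
\]
where we used~\eqref{eq:ibp} again. The term $f=e$ contributes $\frac13\E[\xi_e^3p_e]$. Add these and sum over $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:master}]
We apply Lemma~\ref{lem:CO} to $\Phi=T$. Fix $f$ and $t$, and work on $\{\xi_f>t\}$. A tilde denotes evaluation at $\xi^{f,t}$. Write $T=T_1+T_2$, where
\[
T_1=\sum_eq_e\int_0^tk_e(s)\,ds,\qquad T_2=\sum_eq_e\int_t^\infty k_e(s)\,ds.
\]

\medskip\noindent\textbf{The term $T_1$.}
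The coefficients $\int_0^tk_e$ lie in $[0,\theta t]$, and they do not change when $\xi_f$ is lowered to $t$. For $e\ne f$ we have $-\delta_e^{f,t}\le\tilde q_e-q_e\le0$. Also $-\delta_f^{f,t}\le\tilde q_f-q_f\le\tilde p_f$. By~\eqref{eq:delta}, $|\tilde T_1-T_1|\le\theta t\,\tilde p_f$. Therefore
\begin{equation}\label{eq:T1}
\big|\E[\tilde T_1-T_1\mid\cF_t]\big|\le\theta\,t\,\pi_f(t).
\end{equation}

\medskip\noindent\textbf{The term $T_2$.}
Let $s\ge t$. Then $\tilde k_f(s)=0$, and $\tilde k_e(s)=\1_{\xi_e>s}\E[\tilde q_e\mid\cF_s]$ for $e\ne f$. Conditioning on $\cF_s$ inside the integral gives
\[
\E[T_2-\tilde T_2\mid\cF_t]=\E\Big[\int_t^\infty\sum_e\big(k_e(s)^2-\tilde k_e(s)^2\big)\,ds\Bigm|\cF_t\Big].
\]
For every $e$, including $e=f$, we have $0\le k_e(s)-\tilde k_e(s)\le\1_{\xi_e>s}\E[\delta_e^{f,t}\mid\cF_s]$. Together with~\eqref{eq:mono}, this yields
\begin{equation}\label{eq:T2}
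0\le\E[T_2-\tilde T_2\mid\cF_t]\le2\theta\,u_f(t),
\qquad\text{where } u_f(t)=\E\Big[\sum_e(\xi_e-t)_+\,\delta_e^{f,t}\Bigm|\cF_t\Big].
\end{equation}

\medskip\noindent\textbf{Summation.}
Since $\E\pi_f(t)=e^{-t}P_f(t)$, \eqref{eq:mono} gives
\[
\sum_f\E\int_0^{\xi_f}t^2\pi_f(t)^2\,dt\le\alpha\sum_f\int_0^\infty t^2e^{-t}P_f(t)\,dt=\alpha m.
\]
By the Cauchy--Schwarz inequality and~\eqref{eq:delta},
\[
u_f(t)^2\le\pi_f(t)\,\E\Big[\sum_e(\xi_e-t)_+^2\,\delta_e^{f,t}\Bigm|\cF_t\Big].
\]
So Lemma~\ref{lem:transport} gives $\sum_f\E\int_0^{\xi_f}u_f(t)^2dt\le\alpha m$. Now Lemma~\ref{lem:CO}, \eqref{eq:T1}, \eqref{eq:T2} and the triangle inequality give $\sqrt{\var T}\le3\theta\sqrt{\alpha m}$. The theorem follows from Lemmas~\ref{lem:stein} and~\ref{lem:kernel}.
\end{proof}

\subsection{Proof of the Berry--Esseen bound for matroids}

\begin{lem}\label{lem:lower}
Under Assumptions~\ref{as:problem} and~\ref{as:weights}, $\sigma^2\ge c_0^2S/24$. If $h(y)=y$, then $\sigma^2\ge S/(3\alpha)$.
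\end{lem}

\begin{proof}
By~\eqref{eq:variance} and Jensen's inequality, $\sigma^2\ge\sum_e\int_0^\infty(\E k_e(t))^2dt$, where
\[
\E k_e(t)=\int_t^\infty e^{-y}h'(y)P_e(y)\,dy.
\]
If $h(y)=y$, this is at least $(\theta_e-\alpha t)_+$, which gives the second claim. In general, $P_e$ is nonincreasing, so $\int_0^1e^{-y}P_e(y)dy\ge\theta_e/2$. Hence $\E k_e(t)\ge c_0(\theta_e/2-t)_+$, which gives the first claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matroid}]
Let $\zeta_e$ be the first time $t\ge0$ at which $e$ is spanned by $\{f:\xi_f\le t\}$, and let $G_e(t)=\pr(\zeta_e>t)$. Then $G_e(t)=e^{-t}P_e(t)$, so that
\[
\E\zeta_e=\theta_e\qquad\text{and}\qquad\E g_e(t)=\int_t^\infty G_e(y)\,dy.
\]
An unrevealed element that is already spanned is not used. Hence~\eqref{eq:mono} improves to $g_e(t)\le\theta_e\1_{\zeta_e>t}$. By~\eqref{eq:variance}, it follows that $\sigma^2\le\sum_e\theta_e^2\,\E\zeta_e=S$.

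It also follows that $\int_t^\infty G_e\le\theta_eG_e(t)$. Using this twice,
\[
\E[\xi_e^2p_e]=\int_0^\infty y^2G_e(y)\,dy\le2\theta_e\int_0^\infty yG_e(y)\,dy\le2\theta_e^2\int_0^\infty G_e(y)\,dy=2\theta_e^3.
\]
Thus $m\le2S$. Theorem~\ref{thm:master} and Lemma~\ref{lem:lower} complete the proof. For exponential weights the constant is $18\sqrt2<26$.
\end{proof}

\subsection{Proof of the criterion for the CLT}

Run the greedy algorithm on $\xi$. Let $N_k$ be the number of elements not yet spanned when $k$ basis elements remain to be chosen. By memorylessness, this stage lasts for time $Y_k/N_k$, where $Y_1,\dots,Y_r$ are i.i.d.\ $\Exp(1)$ and independent of $(N_k)$. Every element is spanned when the algorithm ends. Therefore
\begin{equation}\label{eq:thetaN}
\theta=\max_e\E\zeta_e\le\sum_{k=1}^r\E[1/N_k].
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:iff}]
Sufficiency follows from Theorem~\ref{thm:matroid}. Conversely, suppose that $\wh W\Rightarrow Z$. For exponential weights,
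\[
W=\sum_{k=1}^rA_kY_k,\qquad\text{where } A_k=k/N_k.
\]
Conditioning on $(N_k)$ gives $\sum_k\E A_k^2\le\sigma^2$. Let $A_*=\max_kA_k$, let $k_*$ be the first index attaining it, and put $W'=W-A_*Y_{k_*}$. Then $Y_{k_*}$ is an $\Exp(1)$ variable independent of $(A_*,W')$, and $\|W'-\E W\|_2\le3\sigma$.

Suppose that $\pr(A_*\ge\varepsilon\sigma)\ge\varepsilon$ along a subsequence, for some $\varepsilon>0$. Choose $K$ such that $\pr(W'-\E W<-K\sigma)\le\varepsilon/2$ for all members of the sequence. Along the subsequence,
\[
\pr(\wh W>x)\ge\frac\varepsilon2\,e^{-(x+K)/\varepsilon}\qquad\text{for all }x>0.
\]
For large $x$ this contradicts the Gaussian limit. So $A_*/\sigma\to0$ in probability. Since $\E A_*^2\le\sigma^2$, also $\E A_*=o(\sigma)$.

For any fixed $J$, \eqref{eq:thetaN} and the Cauchy--Schwarz inequality give
\[
\theta\le\sum_{k=1}^r\frac{\E A_k}k\le(1+\log J)\,\E A_*+\frac\sigma{\sqrt J}.
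\]
Hence $\theta=o(\sigma)$. Since $\sigma^2\le S$, this proves necessity.
\end{proof}

\subsection{Proof of the CLT for the log-partition function}

\begin{proof}[Proof of Theorem~\ref{thm:gibbs}]
Here $r=n-1$. Since $P_e$ is nonincreasing, $\E[\xi_e^2p_e]\le\E[\xi_e^2]\,\theta_e=2\theta_e$, and so $m\le2r$. Part (a) follows from Theorem~\ref{thm:master}, Lemma~\ref{lem:lower} and~\eqref{eq:powermean}, using $\theta,\alpha\le1$.

In part (b), $\theta_e=\theta=r/N$ for all $e$. The case $\beta=\infty$ is Corollary~\ref{cor:transitive}. For $\beta<\infty$ put
\[
L=\theta+\frac1{1+\beta}.
\]
By~\eqref{eq:kirchhoff}, $P_e(y)\ge e^{-\beta y}P_e(0)$. Hence $\alpha\le\min(1,(1+\beta)\theta)\le2\theta/L$, and Lemma~\ref{lem:lower} gives $\sigma^2\ge N\theta^2L/6$. We claim that
\begin{equation}\label{eq:m}
m\le CN\theta L^2.
\end{equation}
Given this, Theorem~\ref{thm:master} bounds the distance by $C/\sqrt{NL}$. Moreover, \eqref{eq:variance} and~\eqref{eq:mono} give
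\[
\sigma^2\le\theta\sum_e\E[\xi_ep_e]\le\theta\sqrt{rm}\le CN\theta^2L.
\]
Since $NL=r+N/(1+\beta)$, part (b) follows.

It remains to prove~\eqref{eq:m}. For $L\ge1/100$ it follows from $m\le2r$. Otherwise put $\tau=10L$. Realize each $\xi_f$ as the first point of a unit-rate Poisson process. Let $H_j$ consist of the edges whose process has a point in $((j-1)\tau,j\tau]$. The graphs $H_j$ are i.i.d., and each contains a given edge with probability $1-e^{-\tau}\ge9L$.

Let $R_j(e)$ be the effective resistance between the ends of $e$ in $H_j\setminus\{e\}$, with unit conductances, and let $\rho_j(e)=R_j(e)/(1+R_j(e))$. For $e\in H_j$, this is the probability that $e$ lies in a uniform maximal forest of $H_j$. Hence $\sum_{e\in H_j}\rho_j(e)\le r$. Since $\rho_j(e)$ is independent of the event $\{e\in H_j\}$, transitivity gives
\[
\bar\rho:=\E\rho_j(e)\le\frac\theta{9L}\le\frac19.
\]

Now give $e$ a weight $y\ge2\tau$, and let $J=\lfloor y/(2\tau)\rfloor$. For $j\le J$, every edge of $H_j\setminus\{e\}$ has weight at most $y/2$. If $\rho_j(e)\le1/2$, then~\eqref{eq:kirchhoff} and Rayleigh monotonicity give
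\[
p_e(\xi^{e,y})\le e^{-\beta y/2}R_j(e)\le2e^{-\beta y/2}\rho_j(e).
\]
Use the first such $j$, if there is one. Since $\pr(\rho_j(e)>1/2)\le2\bar\rho\le1/2$, we obtain
\[
P_e(y)\le2e^{-\beta y/2}\sum_{j\ge1}2^{-(j-1)}\bar\rho+2\bar\rho\,2^{-(J-1)}\le\frac\theta L\big(e^{-\beta y/2}+2^{-J}\big).
\]
Consequently,
\[
\int_0^\infty y^2e^{-y}P_e(y)\,dy\le4\tau^2\theta+\frac{C\theta}L\Big(\frac1{(1+\beta)^3}+\tau^3\Big)\le C\theta L^2.
\]
Summing over $e$ gives~\eqref{eq:m}.
\end{proof}

\subsection{Proof of the Euclidean bound}

The cost of inserting a point is not a local quantity. We express it as a local term plus an integral of the gradient along a short segment, and then use the stability of the gradient. The notation in this subsection is independent of the preceding ones.

\subsubsection*{The model}
Let $N\in\{n,n^{20}\}$. Let $X_1,\dots,X_N$ be i.i.d.\ with a law $\mu$ on $\Lambda\cup\{\varnothing\}$ that has density $1/N$ on $\Lambda$. The value $\varnothing$ means that the point is absent. Put $I_i=\1_{X_i\ne\varnothing}$, so that $\E I_i=n/N$. Let $F$ be the length of the minimal spanning tree on the points that are present, and let $\sigma^2=\var F$.

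For $N=n$ this is the i.i.d.\ model. For $N=n^{20}$ it is within total variation distance $n^{-18}$ of the Poisson model. In both models the length has fourth moment $O(n^6)$, so their means and variances differ by $o(1/n)$. It therefore suffices to prove the bound for $F$.

Kesten and Lee~\cite{KL} proved, in both the i.i.d.\ and the Poisson model, that $(L_n-\E L_n)/\sqrt n$ converges to a nondegenerate normal law. By Fatou's lemma,
\begin{equation}\label{eq:KL}
\sigma^2\ge cn\qquad\text{for large }n.
\end{equation}

Call a family of random variables \emph{negligible} if, for all $k$ and $A$, their $L^k$ norms are uniformly $O(n^{-A})$. We write $U\lesssim V$ if $U\le(\log n)^CV$ plus a negligible variable. All variables below are bounded by a power of $n$. Negligibility is preserved by multiplication by such variables, by conditional expectations, by integration over $\Lambda$, and by sums of polynomially many terms.

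Let $\cG_i=\sigma(X_1,\dots,X_i)$. Let $\E_i$ denote integration over $X_i$ alone. Let $\nabla_jU$ be $U$ minus its value when $X_j$ is replaced by $\varnothing$. Finally, let $\eta_i$ and $\eta_{ij}$ be the point sets with $X_i$, respectively $X_i$ and $X_j$, removed.

\subsubsection*{The insertion cost}
For a finite set $\eta$ and $z\in\Lambda$, put $a(z;\eta)=F(\eta\cup\{z\})-F(\eta)$. Euclidean minimal spanning trees have degrees bounded by a constant~\cite{AS}. Hence $a(\cdot\,;\eta)$ is $C$-Lipschitz. Its gradient is almost everywhere equal to
\[
Y(z;\eta)=\sum_{y}\frac{z-y}{|z-y|},
\]
where $y$ runs over the neighbors of $z$ in the tree on $\eta\cup\{z\}$.

When a point is inserted, the new tree is contained in the old tree together with the edges at the new point. So only boundedly many edges change, and
\begin{equation}\label{eq:stable}
\sum_{i\ne j}I_i\,|Y(X_i;\eta_i)-Y(X_i;\eta_{ij})|\le CI_j.
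\end{equation}

Next we find places where the insertion cost is local. Shielding a region by a local configuration is an idea from~\cite{KL,CS}. Let $\delta=1/(8d)$, and partition $\Lambda$ into congruent cubes $Q$ with diameter in $[\delta/2,\delta]$. Choose a sublattice of the cube centers with spacing in $[21d,22d]$. Call its points $v$ with $B(v,10d)\subset\Lambda$ \emph{sites}. Let $s_0,\dots,s_d$ be the vertices of a regular simplex inscribed in the unit sphere.

A site $v$ is an \emph{anchor} for $\eta$ if $B(v,10d)$ contains exactly $d+1$ points of $\eta$, one in each ball $B(v+s_k,\delta)$.

\begin{lem}\label{lem:anchor}
If $v$ is an anchor for $\eta$ and $z\in B(v,\delta)$, then $a(z;\eta)=a(z;\eta_0)$, where $\eta_0=\eta\cap B(v,10d)$.
\end{lem}

\begin{proof}
Distances within $\eta_0\cup\{z\}$ are at most $3$, and all distances from this set to the other points exceed $3$. So Kruskal's algorithm connects this set internally, and afterwards treats it as a single vertex. The same is true of $\eta_0$. It remains to check that $z$ does not shorten the distance to an outside point $w$.

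Let $\rho=|w-v|\ge10d$. For some $k$ we have $\langle s_k,w-v\rangle\ge\rho/d$, and then $|w-v-s_k|\le\rho-1/(2d)$. The corresponding point of $\eta_0$ is within distance $\rho-1/(2d)+\delta<\rho-\delta\le|w-z|$ of $w$.
\end{proof}

For each cube $Q$, choose the nearest anchor within distance $\log n$ of its center, breaking ties by a fixed rule. Let $t_Q$ be the vector from the center to that anchor. For $x\in Q$ put $\ell(x;\eta)=a(x+t_Q;\eta)$. If there is no such anchor, put $t_Q=0$ and $\ell=0$.

By Lemma~\ref{lem:anchor}, $|\ell|\le C$, and both $t_Q$ and $\ell(x;\eta)$ depend only on the points within distance $2\log n$ of $x$. Moreover, $t_Q$ belongs to a deterministic set $\mathcal T\ni0$ of at most $C(\log n)^d$ lattice vectors, each of length at most $\log n$.

Consider the event that every cube has an anchor within distance $\log n$, and that every ball of radius $4\log n$ contains at most $(\log n)^{d+1}$ points. For a unit Poisson process, the sites are anchors independently with a probability bounded below. So this event fails with probability $O(e^{-c\log^2n})$. Each of $\eta_i$ and $\eta_{ij}$ has the law of that Poisson process conditioned on an event of probability at least $c/\sqrt N$. Hence, outside an event of negligible probability, all these sets have both properties. For each such set $\eta$, every $Q$, and almost every $x\in Q$,
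\begin{equation}\label{eq:segment}
a(x;\eta)=\ell(x;\eta)-\int_0^1\langle Y(x+st_Q;\eta),t_Q\rangle\,ds.
\end{equation}
In particular, $\sup_x|a(x;\eta)|\lesssim1$.

Put $a_i(x)=a(x;\eta_i)$ and $a_i(\varnothing)=0$. Define
\[
b_i(x)=\E[a_i(x)\mid\cG_{i-1}],\qquad\bar b_i=b_i-\int b_i\,d\mu.
\]
Then $\bar b_i(X_i)=\E[F\mid\cG_i]-\E[F\mid\cG_{i-1}]$. The functions $a_i$, $b_i$ and $\bar b_i$ are uniformly $\lesssim1$, also after $X_j$ is removed. For $i\ne j$ set
\[
H_{ij}=I_iI_j\Big(|Y(X_i;\eta_i)-Y(X_i;\eta_{ij})|+\1_{|X_i-X_j|\le4\log n}\Big).
\]
By~\eqref{eq:stable} and the bound on the number of points in a ball,
\begin{equation}\label{eq:Hsum}
\sum_{i\ne j}H_{ij}\lesssim I_j\qquad\text{for each }j.
\end{equation}

\begin{lem}\label{lem:second}
For $i\ne j$,
\[
\int|\nabla_ja_i|\,d\mu\lesssim\E_iH_{ij}
\qquad\text{and}\qquad
\int\big(|\nabla_jb_i|+|\nabla_j\bar b_i|\big)\,d\mu\lesssim\E[H_{ij}\mid\cG_{i-1}].
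\]
\end{lem}

\begin{proof}
We may assume that $I_j=1$. The points $x$ within distance $2\log n$ of $X_j$ are handled by $|\nabla_ja_i|\lesssim1$ and the indicator in $H_{ij}$. For the other points, $t_Q$ and $\ell$ are the same for $\eta_i$ and $\eta_{ij}$. Then~\eqref{eq:segment} bounds $|\nabla_ja_i(x)|$ by
\[
\log n\sum_{t\in\mathcal T}\int_0^1\1_{x+st\in\Lambda}\,|Y(x+st;\eta_i)-Y(x+st;\eta_{ij})|\,ds.
\]
Integrating over $x$ proves the first claim. If $j>i$, then $\nabla_jb_i=0$. If $j<i$, then $\nabla_jb_i(x)=\E[\nabla_ja_i(x)\mid\cG_{i-1}]$. So the second claim follows from the first.
\end{proof}

\subsubsection*{Two general inequalities}
Let $X_i'$ be independent copies of the $X_i$, and let $\E'$ integrate over them. Put
\begin{gather*}
D_i=b_i(X_i)-b_i(X_i'),\qquad\Delta_i=a_i(X_i)-a_i(X_i'),\\
U_i=\tfrac12\E'[D_i\Delta_i],\qquad U_i^*=\E'[|D_i|\Delta_i].
\end{gather*}
The next lemma is a version of Chatterjee's method~\cite{Chatterjee08}, with the monotonicity argument of Shao and Zhang~\cite{SZ}. We include the short proof.

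\begin{lem}\label{lem:SZ}
With $T=\sum_iU_i$ and $T^*=\sum_iU_i^*$, we have $\dk(\wh F,Z)\le\big(\sqrt{\var T}+2\|T^*\|_2\big)/\sigma^2$.
\end{lem}

\begin{proof}
Let $\wh F^i=\wh F-\Delta_i/\sigma$, the value after $X_i$ is replaced by $X_i'$. Exchanging $X_i$ and $X_i'$ swaps $\wh F$ and $\wh F^i$, and changes the signs of $D_i$ and $\Delta_i$. Hence, for Lipschitz $\phi$,
\[
\E[\wh F\phi(\wh F)]=\frac1\sigma\sum_i\E[\bar b_i(X_i)\phi(\wh F)]=\frac1{2\sigma}\sum_i\E\big[D_i\big(\phi(\wh F)-\phi(\wh F^i)\big)\big].
\]
In particular, $\E T=\sigma^2$.

Let $\phi$ be the bounded solution of $\phi'(w)-w\phi(w)=\1_{w\le z}-\pr(Z\le z)$. Then $|\phi'|\le1$, and $w\phi(w)$ is nondecreasing and bounded by $1$ in absolute value~\cite[Lemma 2.3]{CGS}. The function $\psi(w)=w\phi(w)-\1_{w\le z}$ is nondecreasing, with $|\psi|\le2$, and
\[
|\phi(u)-\phi(v)-\phi'(u)(u-v)|\le(u-v)(\psi(u)-\psi(v)).
\]
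Using the exchange symmetry once more,
\[
\Big|\E[\wh F\phi(\wh F)]-\frac{\E[T\phi'(\wh F)]}{\sigma^2}\Big|
\le\frac1{2\sigma^2}\sum_i\E\big[|D_i|\Delta_i\big(\psi(\wh F)-\psi(\wh F^i)\big)\big]
=\frac{\E[T^*\psi(\wh F)]}{\sigma^2}.
\]
The equation for $\phi$ now gives the claim.
\end{proof}

\begin{lem}\label{lem:centered}
For any square-integrable functions $V_1,\dots,V_N$ of $(X_1,\dots,X_N)$,
\[
\E\Big(\sum_i(V_i-\E_iV_i)\Big)^2\le\sum_i\E V_i^2+\sum_{i\ne j}\E(\nabla_jV_i)^2.
\]
\end{lem}

\begin{proof}
The operators $\Pi_i=1-\E_i$ are commuting orthogonal projections. For $i\ne j$,
\[
\E[\Pi_iV_i\cdot\Pi_jV_j]=\E[\Pi_i\Pi_jV_i\cdot\Pi_i\Pi_jV_j]\le\tfrac12\big(\|\Pi_jV_i\|_2^2+\|\Pi_iV_j\|_2^2\big).
\]
Also $\Pi_jV_i=\Pi_j\nabla_jV_i$. Sum over $i$ and $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
By Lemma~\ref{lem:SZ} and~\eqref{eq:KL}, it suffices to show that $\var T+\|T^*\|_2^2\lesssim n$.

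\medskip\noindent\textbf{Step 1: averaging over one point.}
We have $|D_i\Delta_i|\lesssim I_i+\1_{X_i'\ne\varnothing}$, so $\E U_i^2\lesssim n/N$. Since $D_i$ and $\Delta_i$ are $\lesssim1$, Lemma~\ref{lem:second} gives
\[
\E(\nabla_jU_i)^2\lesssim\E|\nabla_jD_i|+\E|\nabla_j\Delta_i|\lesssim\E H_{ij}.
\]
The same two bounds hold for $U_i^*$, and $\E_iU_i^*=0$ by antisymmetry. Lemma~\ref{lem:centered} and~\eqref{eq:Hsum} yield
\[
\|T^*\|_2^2\lesssim n\qquad\text{and}\qquad\Big\|T-\sum_i\E_iU_i\Big\|_2^2\lesssim n.
\]
It remains to bound the variance of $\sum_i\E_iU_i$.

\medskip\noindent\textbf{Step 2: passing to the gradient.}
We have
\[
\E_iU_i=\int a_i\bar b_i\,d\mu=\frac1N\int_\Lambda a_i(x)\bar b_i(x)\,dx.
\]
Insert~\eqref{eq:segment} and substitute $z=x+st_Q$. Up to a negligible term, this gives $\E_iU_i=\E_iV_i$, where
\begin{align*}
V_i&=I_i\Big(\ell(X_i;\eta_i)\,\bar b_i(X_i)-\langle Y(X_i;\eta_i),w_i(X_i)\rangle\Big),\\
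w_i(z)&=\sum_Qt_Q\int_0^1\1_{z-st_Q\in Q}\,\bar b_i(z-st_Q)\,ds.
\end{align*}
Here the $t_Q$ are computed for $\eta_i$. Note that $|V_i|\lesssim I_i$, also after another point is removed. The gain is that $V_i$ involves the tree on the actual configuration, to which~\eqref{eq:stable} applies.

\medskip\noindent\textbf{Step 3: the effect of one point.}
Fix $j$, and let $i\ne j$. If $|X_i-X_j|>4\log n$, then removing $X_j$ changes neither $\ell(X_i;\eta_i)$ nor the vectors $t_Q$ that enter $w_i(X_i)$. Therefore, in all cases,
\[
|\nabla_jV_i|\lesssim H_{ij}+R_{ij},\qquad\text{where }
R_{ij}=I_i\sum_{t\in\mathcal T}\int_0^1\1_{X_i-st\in\Lambda}\,|\nabla_j\bar b_i(X_i-st)|\,ds.
\]
The variable $R_{ij}$ is $\cG_i$-measurable, and $R_{ij}\lesssim1$. By Lemma~\ref{lem:second},
\[
\E[R_{ij}\mid\cG_{i-1}]\lesssim\E[H_{ij}\mid\cG_{i-1}].
\]

Let $A=\sum_{i\ne j}\E[H_{ij}\mid\cG_{i-1}]$. The usual dual form of Doob's inequality reads
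\[
\E A^2=\E\sum_{i\ne j}H_{ij}\,\E[A\mid\cG_{i-1}]
\le\Big\|\sum_{i\ne j}H_{ij}\Big\|_2\,\Big\|\max_i\E[A\mid\cG_i]\Big\|_2
\le2\Big\|\sum_{i\ne j}H_{ij}\Big\|_2\|A\|_2.
\]
Thus $\E A^2\lesssim n/N$, by~\eqref{eq:Hsum}. By orthogonality of martingale differences,
\[
\E\Big(\sum_{i\ne j}\big(R_{ij}-\E[R_{ij}\mid\cG_{i-1}]\big)\Big)^2\le\sum_{i\ne j}\E R_{ij}^2\lesssim\sum_{i\ne j}\E H_{ij}\lesssim\frac nN.
\]
Finally, $|\nabla_jV_j|=|V_j|\lesssim I_j$. Altogether,
\begin{equation}\label{eq:rowsum}
\E\Big(\sum_i|\nabla_jV_i|\Big)^2\lesssim\frac nN.
\end{equation}

\medskip\noindent\textbf{Step 4: conclusion.}
The Efron--Stein inequality and~\eqref{eq:rowsum} give $\var\sum_iV_i\lesssim n$. Lemma~\ref{lem:centered} and~\eqref{eq:rowsum} give $\|\sum_i(V_i-\E_iV_i)\|_2^2\lesssim n$. Hence $\var\sum_i\E_iU_i\lesssim n$, which completes the proof.
\end{proof}

\section{Closing remarks and further work}\label{sec:future}

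\subsection{Matchings and tours}
Property (P2) fails for matchings and tours, where changing one weight can alter the optimizer along a long alternating cycle. Our argument gives no result for these problems. An extension would have to exploit cancellations along such cycles.

\subsection{General matroids at positive temperature}
For $\beta<\infty$, the proof of Theorem~\ref{thm:master} uses only (P1) and (P2). It therefore applies to every family whose Gibbs measures are negatively correlated for all weights. Some matroids do not have this property.

\begin{problem}
Does the bound $C/\sqrt r$ hold for every transitive matroid, uniformly in $\beta$?
\end{problem}

\subsection{Exact rates}
Theorem~\ref{thm:matroid} is optimal over the class of all matroids, but we have not proved a matching lower bound for the MSTP on $K_n$ or on lattices. In Theorem~\ref{thm:euclid}, the logarithmic factor comes from bounding the distance to an anchor and the local number of points by their maxima over the cube.

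\begin{problem}
Remove the logarithmic factor from Theorem~\ref{thm:euclid}. Show that the distance to the normal law for the MSTP on $K_n$ is at least $c/\sqrt n$.
\end{problem}

\end{document}
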